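\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title[Algebraic NCDG structures]{Algebraic non-commutative dg-structures on moduli spaces of semistable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\Lo}{\otimes^{\mathbf{L}}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
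\newcommand{\REnd}{\mathbf{R}\mathrm{End}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\DRep}{DRep}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\begin{abstract}
Toda covered a fine moduli space of stable sheaves by non-commutative dg-charts, which are formal in the commutator direction and are glued without a cocycle condition. We replace this structure by an algebraic and global one, defined for all semistable sheaves on any projective scheme. The moduli space carries a canonical sheaf of dg-algebras, obtained from Verdier quotients of the category of perfect complexes. It is Zariski locally described by connective dg-algebras of finite type, with no completion. Their derived categories embed fully faithfully into that of the scheme, and their derived representation stacks, in every dimension, are open in derived moduli stacks of semistable sheaves. For fine moduli spaces, quasi NCDG structures are recovered by completion.
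\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to show that the non-commutative dg-structures on moduli spaces of sheaves are algebraic rather than formal, that they come from a single sheaf of dg-algebras, and that they extend across the strictly semistable locus. We begin with the formal theory, then state our results and compare the two.

\subsection{Quasi NCDG structures}
Let $(X,\oO_X(1))$ be a polarized projective scheme and $\alpha\ne0$ a Hilbert polynomial. We write $\fM_\alpha$ for the derived moduli stack of semistable sheaves with Hilbert polynomial $\alpha$. We write $M_\alpha$ for the projective moduli scheme, whose closed points are the polystable sheaves. The polynomial $\alpha$ is \emph{primitive} if its values at the integers are coprime. In this case $M_\alpha$ is a fine moduli space of stable sheaves, and $\fM_\alpha=\bM_\alpha\times B\mathbb{G}_m$ for a derived scheme $\bM_\alpha$.

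For primitive $\alpha$, Toda~\cite{To1} constructed a \emph{quasi NC structure} on $M_\alpha$. This is a cover by affine NC schemes in the sense of Kapranov~\cite{Kap}, together with isomorphisms on the overlaps. Its dg-analogue is called a \emph{quasi NCDG structure}.

\begin{thm}\emph{(\cite[Theorem~1.2]{To2})}\label{intro:toda}
For primitive $\alpha$, the dg-moduli space $(N_\alpha,\oO_{N_\alpha,\bullet})$ of~\cite{BFHR} has a smooth quasi NCDG structure which truncates to the quasi NC structure of $M_\alpha$.
\end{thm}

This theorem has three limitations. The charts are completed along commutators, so they only see families over almost commutative bases. No compatibility is obtained on triple overlaps. Finally, strictly semistable sheaves are excluded.

\subsection{Algebraic NCDG structures}
For an open subset $U\subset M_\alpha$, let ${}^\perp U\subset\Perf(X)$ consist of the complexes $F$ with $\RHom(F,E)=0$ for all polystable $E\in U$. Fix $p\gg0$ and put $r=\alpha(p)$. We define $\aA_\alpha$ to be the sheaf of dg-algebras on $M_\alpha$ associated with the presheaf
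\begin{align}\label{intro:A}
U\mapsto \End_{\Perf(X)/{}^\perp U}(\oO_X(-p)).
\end{align}
From this definition it is not clear that $\aA_\alpha$ is connective, or that it determines any moduli space. Our main result shows both.

We call a dg-algebra \emph{of finite type} if it is quasi-isomorphic to a dg-algebra $\bC\langle Z\rangle$, free as a graded algebra, with finitely many generators in each degree $\le0$ and none in positive degrees. Such an algebra $A$ has derived representation schemes $\DRep_m(A)$. Its localizations form a sheaf $\widetilde A$ on the affine scheme $\Rep_r(H^0A)/\!/\GL_r$ (cf.~Subsection~\ref{subsec:affine}).

\begin{thm}\emph{(Theorem~\ref{thm:main})}\label{intro:main}
Let $X$ and $\alpha$ be arbitrary. Then $M_\alpha$ is covered by affine open subsets $U_F$, attached to perfect complexes $F$, such that the dg-algebra $A_F=\End_{\Perf(X)/F}(\oO_X(-p))$ has the following properties.

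(i) It is of finite type.

(ii) There is a t-exact fully faithful functor $D(A_F)\to D(X)$. It identifies the finite dimensional $H^0A_F$-modules with a Serre subcategory of the category of semistable sheaves whose Hilbert polynomials are proportional to $\alpha$.

(iii) For every $m\ge1$, this functor identifies $[\DRep_m(A_F)/\GL_m]$ with the part of $\fM_{m\alpha/r}$ lying over an affine open subset of $M_{m\alpha/r}$. For $m=r$ this subset is $U_F$.

(iv) The sheaf $\aA_\alpha|_{U_F}$ is quasi-isomorphic to $\widetilde A_F$.
\end{thm}

We summarize (i) and (iv) by saying that $\aA_\alpha$ is an \emph{algebraic NCDG structure of degree $r$} on $M_\alpha$. The algebra $A_F$ classifies families of sheaves over arbitrary connective associative dg-algebras (Proposition~\ref{prop:moduli}).

Part (ii) contains a statement of independent interest. For each semistable sheaf $E$ there is one complex $F$, orthogonal to $E$, such that all coherent sheaves orthogonal to $F$ are semistable, whatever their multiplicity. To prove it we establish a restriction theorem for Gieseker semistable sheaves with arbitrary support (Proposition~\ref{prop:restrict}).

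\subsection{Completions}
On a fine moduli space, $\aA_\alpha$ is locally a matrix algebra, and we can return to the formal theory.

\begin{thm}\emph{(Theorem~\ref{thm:fine}, Theorem~\ref{thm:quasi})}\label{intro:fine}
Suppose that $\alpha$ is primitive.

(i) One can choose the charts so that $A_F\simeq\Mat_r(\Lambda)$, where $\Lambda=\bC\langle Z\rangle$ is of finite type and $\Spec\Lambda^{ab}=\bM_\alpha|_{U_F}$. The NC completion of the finitely presented algebra $H^0\Lambda$ is the NC structure on $U_F$ constructed in~\cite{To1}.

(ii) The algebras $\Lambda$ induce a smooth quasi NCDG structure on every smooth commutative dg-scheme presenting $\bM_\alpha$. It truncates to the quasi NC structure of $M_\alpha$.
\end{thm}

Thus Toda's NC charts are algebraizable, and after passing to matrices they are governed by one global sheaf. We do not assert that the degree can always be lowered from $r$ to $1$ globally. It can be when there is a perfect complex $L$ with $\RHom(L,E)\cong\bC$ for all $E\in M_\alpha$ (cf.~Subsection~\ref{subsec:exam}). We work with the intrinsic derived moduli space, which may differ from the finite model $N_\alpha$ in high degrees (Remark~\ref{rmk:model}).

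\subsection{Related works}
For unobstructed families of vector bundles and of quiver representations, Dyer-Polishchuk~\cite{DP} glued the formal charts into algebroids. Pridham~\cite{Pri} studied moduli functors on associative dg-algebras as prestacks. Toda~\cite{To3} described the classical stack of semistable sheaves on a smooth variety by quivers with convergent relations, locally in the analytic topology of $M_\alpha$.

Our method follows the view of Kontsevich-Rosenberg~\cite{KR} that an algebra should be studied through all its representation schemes. The idea of covering moduli spaces by universal localizations~\cite{Sch} is taken from Le Bruyn~\cite{LB} and Adriaenssens-Le Bruyn~\cite{ALB}, who treat quivers without relations. For derived universal localization see~\cite{Dw}. Cohomological criteria for semistability go back to Faltings~\cite{Fal} on curves. In higher dimension, for a fixed Hilbert polynomial, they are due to \'Alvarez-C\'onsul and King~\cite{ACK} and to Hein-Ploog~\cite{HP}; the results of~\cite{ACK} are an essential input here. Proposition~\ref{prop:restrict} uses the stabilization strategy of Mehta-Ramanathan~\cite{MR}. Restriction theorems for Gieseker semistability of torsion free sheaves on smooth varieties were proved by Pavel~\cite{Pav}.

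\subsection{Plan of the paper}
Section~\ref{sec:alg} treats localizations of dg-algebras and defines algebraic NCDG structures. Section~\ref{sec:chart} constructs charts of $D(X)$. Section~\ref{sec:ss} shows that small charts contain only semistable sheaves. Theorems~\ref{intro:main} and~\ref{intro:fine} are proved in Section~\ref{sec:moduli}.

\subsection{Notation and convention}
We work over $\bC$ with cohomological gradings. \emph{Connective} means $H^{>0}=0$. We write $D(X)$ for the derived category of quasi-coherent sheaves and $D(A)$ for that of right dg-modules, both with their dg-enhancements. Quotients of small dg-categories are Drinfeld quotients~\cite{Dri}. They are strictly functorial in the subcategory, so (\ref{intro:A}) is a presheaf of dg-algebras. A dg-module is \emph{projective} if it is a direct summand of some $A^{\oplus m}$ with $m$ finite. The Hilbert polynomial of a sheaf $\gG$ is $\alpha_\gG$. Polynomials are ordered by their values at large integers.

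\section{Algebraic NCDG structures}\label{sec:alg}
In this section we develop the localization technique which takes the place of completion along commutators.

\subsection{Localizations}
Let $\dD$ be $D(X)$ or $D(A)$, and $\dD^c$ its subcategory of compact, i.e.\ perfect, objects. For $F\in\dD^c$, let $F^\perp\subset\dD$ be the subcategory on which $\RHom(F,-)$ vanishes.

\begin{thm}\emph{(\cite{Nee}, \cite{Ke1})}\label{thm:neeman}
The inclusion $F^\perp\subset\dD$ has a left adjoint $\ell$, which identifies $F^\perp$ with the quotient of $\dD$ by the localizing subcategory generated by $F$. It induces a fully faithful functor $\dD^c/F\to(F^\perp)^c$, whose essential image contains $C\oplus C[1]$ for every compact $C$. If $P\in\dD^c$ and $\RHom(P,-)$ is conservative on $F^\perp$, this functor is an equivalence $F^\perp\simeq D(\REnd(\ell P))$.
\end{thm}

In particular, the orthogonal of a compact object of $F^\perp$ is of the form $(F\oplus F')^\perp$ with $F'\in\dD^c$. Also, if $F^\perp$ is closed under truncations, then $\ell$ preserves $\dD^{\le0}$ by adjunction.

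\begin{lem}\label{lem:loc}
Let $A$ be connective, and $C$ a perfect module such that $C^\perp$ is closed under truncations. Then $A'=\REnd(\ell A)$ is connective, and restriction along $A\to A'$ identifies $D(A')$ with $C^\perp$. If $H^0A$ is a finitely presented algebra, so is $H^0A'$.
\end{lem}
\begin{proof}
The first assertions follow from Theorem~\ref{thm:neeman}, as $A'\simeq\ell A$. For an ordinary algebra $R$, a homomorphism $H^0A'\to R$ is a right $A'$-module structure on the left module $R$. Hence it is a homomorphism $H^0A\to R$ for which $\RHom_A(C,R)=0$. This complex is the base change of a bounded complex of finitely generated projective $H^0A$-modules, so it is acyclic if and only if it is contractible. Therefore $\Hom(H^0A',-)$ commutes with filtered colimits.
\end{proof}

The lemma applies to the cone of a map $\sigma$ of projective modules. Indeed, its orthogonal consists of the modules $W$ such that $\Hom(\sigma,H^iW)$ is bijective for all $i$. We then write $A'=A[\sigma^{-1}]$.

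\subsection{Shrinkings}
Let $A$ be connective and $V$ a finite dimensional semisimple $H^0A$-module. Let $I\subset H^0A$ be its annihilator, and $\overline A=H^0A/I$.

\begin{defi}
A shrinking of $A$ at $V$ is obtained by finitely many steps $A\to A[s^{-1}]$, where $s$ is a square matrix over $H^0A$ which is invertible over $\overline A$.
\end{defi}

After each step $V$ is still a semisimple module with the same endomorphisms, so $\overline A$ does not change. We may also invert an endomorphism of a projective module, by adding the identity of a complement. Since only square matrices are used, we have the following property.
\begin{itemize}
\item[$(*)$] If a finite dimensional $H^0A$-module is a module over a shrinking, so is each of its $H^0A$-submodules.
\end{itemize}

\begin{lem}\label{lem:shrink}
Let $C,C'$ be perfect $A$-modules. The following hold after base change to a suitable shrinking at $V$.

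(i) If $\RHom(C,V)$ is concentrated in degree zero, then $C$ is projective. If $\RHom(C,V)=0$, then $C=0$.

(ii) Suppose that $C,C'$ are projective and $\dim\Hom(C,S)\le\dim\Hom(C',S)$ for all simple summands $S$ of $V$. Then $C$ is a direct summand of $C'$. If equality holds for all $S$, then $C\cong C'$.
\end{lem}
\begin{proof}
Put $\overline C=C\Lo_A\overline A$. As $\overline A$ is semisimple and $V$ is faithful, $H^b\overline C=0$ if and only if $\Ext^{-b}(C,V)=0$.

(i) Let $N=H^bC$ be the top cohomology of $C$. It is finitely generated, and $N/NI=H^b\overline C$. If the latter vanishes, a row of generators of $N$ is killed by a square matrix $s\equiv1$ modulo $I$. Inverting $s$ lowers the top degree of $C$. Applying this repeatedly to $C$ and to the left module $C^\vee$, we make both connective. Choose $A^{\oplus m}\to C$ surjective on $H^0$. Its fiber $K$ is connective, so $\Ext^1(C,K)=H^1(K\Lo_AC^\vee)=0$, and $C$ is projective. If $\overline C=0$, one more step gives $H^0C=0$, hence $C=0$.

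(ii) There are maps $\overline C\to\overline{C'}\to\overline C$ composing to the identity. Lift them to $C$ and $C'$, and invert the composition. In the case of equality, invert also the composition in the opposite order.
\end{proof}

By (ii), a projective module with a non-zero map to each simple summand of $V$ becomes a generator after shrinking.

\subsection{Affine algebraic NCDG structures}\label{subsec:affine}
Let $A=\bC\langle Z\rangle$ be of finite type. The affine derived scheme $\DRep_m(A)$ sends a connective commutative dg-algebra $R$ to the mapping space $\mathrm{Map}(A,\Mat_m(R))$ (cf.~\cite{BKR}). Its coordinate ring is freely generated by the matrix entries of the generators of $A$. Its truncation is the usual scheme $\Rep_m(H^0A)$, and $\DRep_1(A)=\Spec A^{ab}$.

The closed points of $\Rep_r(H^0A)/\!/\GL_r$ are the semisimple modules of dimension $r$. For an open subset $U$, let ${}^\perp U\subset\Perf(A)$ consist of the modules $C$ with $\RHom(C,V)=0$ for all $V\in U$. Let $\widetilde A$ be the sheaf associated with $U\mapsto\End_{\Perf(A)/{}^\perp U}(A)$.

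\begin{defi}
An algebraic NCDG structure of degree $r$ on a scheme $M$ is a sheaf of dg-algebras $\aA$ with the following property. The scheme $M$ is covered by open subschemes $\Rep_r(H^0A)/\!/\GL_r$, with $A$ of finite type, on which $\aA$ is quasi-isomorphic to $\widetilde A$.
\end{defi}

\begin{lem}\label{lem:stalk}
The stalk $\widetilde A_V$ is quasi-isomorphic to the filtered colimit of the shrinkings of $A$ at $V$. It is connective, and the quotient of $H^0\widetilde A_V$ by its Jacobson radical is $\overline A$.
\end{lem}
\begin{proof}
Suppose $\RHom(C,V)=0$. The locus in $\Rep_r(H^0A)$ where $\RHom(C,-)\ne0$ is closed, invariant and disjoint from the closed orbit of $V$. So $C\in{}^\perp U$ for some neighborhood $U$ of $V$, and the stalk is computed in $\Perf(A)/{}^\perp V$. Each shrinking is the quotient by one object of ${}^\perp V$. By Lemma~\ref{lem:shrink}~(i), the thick subcategories generated by these objects form a directed system with union ${}^\perp V$. This gives the colimit description and connectivity. Every element mapping to $1\in\overline A$ becomes invertible in the colimit, which gives the last assertion.
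\end{proof}

\section{Constructions of charts}\label{sec:chart}
In this section we study localizations of $D(X)$ which are affine in the non-commutative sense, and construct them on projective spaces.

\subsection{Charts}
\begin{defi}\label{def:chart}
A chart is a pair $(F,P)$ of perfect complexes on $X$ such that:
\begin{itemize}
\item[(a)] $F^\perp\subset D(X)$ is closed under the standard truncations;
\item[(b)] $\RHom(P,-)$ is t-exact and conservative on $F^\perp$;
\item[(c)] $H^0A$ is finitely presented, where $A=\REnd(\ell P)$.
\end{itemize}
\end{defi}

By Theorem~\ref{thm:neeman}, $A$ is connective and equals the endomorphism algebra of $P$ in $\Perf(X)/F$. Moreover $\RHom(P,-)$ is a t-exact equivalence $F^\perp\simeq D(A)$, with inverse $W\mapsto W\Lo_A\uU$ for $\uU=\ell P$.

We say that $G\in\Perf(X)$ is \emph{projective on the chart} if $\ell G$ is a projective $A$-module. We may replace $P$ by any $G$ for which $\ell G$ is a projective generator. Indeed (c) is Morita invariant: it says that the category of $R$-$H^0A$-bimodules which are finitely generated projective over $R$ commutes with filtered colimits of algebras $R$.

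A chart is \emph{centered at} a polystable sheaf $E$ if $E\in F^\perp$ and the stable summands of $E$ correspond to simple modules. Then every shrinking at $\Hom(P,E)$ is again a chart centered at $E$, by Theorem~\ref{thm:neeman} and Lemma~\ref{lem:loc}.

\begin{prop}\label{prop:finite}
The algebra $A$ of a chart is of finite type.
\end{prop}
\begin{proof}
Call a bimodule pseudo-coherent if, for every $N$, it receives a map from a perfect bimodule with cone in degrees $\le-N$. We first show that the diagonal bimodule $A$ is pseudo-coherent.

For $\mathcal K\in D(X\times X)$ with integral functor $\Phi_{\mathcal K}$, consider the $A$-bimodule
\begin{align*}
\Psi(\mathcal K)=\RHom(P,\ell\,\Phi_{\mathcal K}(\uU)).
\end{align*}
We have $\Psi(\oO_\Delta)=A$, and $\Psi$ sends $D^{\le0}$ into $D^{\le\dim X}$. Also
\begin{align*}
\Psi(\oO(-k)\boxtimes\oO(-k))=\RHom(\ell\oO(k),\uU)\otimes\RHom(\uU,\ell\oO(-k))
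\end{align*}
is perfect. Resolve $\oO_\Delta$ by finite sums of such line bundles, and apply $\Psi$ to the stupid truncations. This proves the claim.

We now construct maps $A_m\to A$, $m\ge1$, from free dg-algebras on finitely many generators, which are bijective on $H^0$ and have cones $N_m$ in degrees $\le-m$. A finite presentation of $H^0A$ gives $A_1$.

Suppose $A_m$ is given. The bimodule $A\Lo_{A_m}A$ is perfect, so the cone $N'$ of the multiplication $A\Lo_{A_m}A\to A$ is pseudo-coherent. As a map of $A_m$-$A$-bimodules, the multiplication has the section $x\mapsto1\otimes x$. Hence $N'\simeq N_m\Lo_{A_m}A[1]$. It follows that $N'$ lies in degrees $\le-m-1$ and that $H^{-m-1}N'=H^{-m}N_m$. By pseudo-coherence this is a finitely generated $H^0A$-bimodule. Represent its generators by pairs $(b,x)$, where $b\in A_m^{1-m}$ is a cocycle mapping to the differential of $x\in A^{-m}$. For each pair, adjoin to $A_m$ a generator of degree $-m$ with differential $b$ and image $x$. This gives $A_{m+1}$. The union of the $A_m$ is the required model.
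\end{proof}

\subsection{Moduli interpretation}
Let $R$ be a connective dg-algebra. A \emph{flat family} over $R$ is a left $R$-module $\fF$ in $D(X)$ with two properties: $\RHom(G,\fF)$ is $R$-perfect for every $G\in\Perf(X)$, and $N\Lo_R\fF$ is a sheaf for every right $H^0R$-module $N$. By Beilinson's resolution, the first property says that the push-forward of $\fF$ to an ambient $\bP^n$ is perfect over $\oO_{\bP^n}\otimes R$. So for commutative $R$ we obtain the usual $R$-points of the derived stack of coherent sheaves.

\begin{prop}\label{prop:moduli}
Let $(F,P)$ be a chart. For every connective dg-algebra $R$, the space $\mathrm{Map}(A,\Mat_m(R))$ is naturally equivalent to the space of flat families $\fF$ over $R$ with $\RHom(F,\fF)=0$, equipped with an isomorphism $\RHom(P,\fF)\cong R^{\oplus m}$.

In particular, finite dimensional $H^0A$-modules correspond to coherent sheaves in $F^\perp$, and $[\DRep_m(A)/\GL_m]$ is an open substack of the derived stack of coherent sheaves.
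\end{prop}
\begin{proof}
The mapping space is the space of $R$-$A$-bimodule structures on the left module $R^{\oplus m}$. Under $D(A)\simeq F^\perp$, bimodules correspond to $R$-modules $\fF$ in $F^\perp$. We check that the resulting $\fF$ are flat families. The module $\RHom(G,\fF)=\RHom_A(\ell G,R^{\oplus m})$ is perfect, because $\ell G$ is perfect. The object $N\Lo_R\fF$ of $F^\perp$ corresponds to $N^{\oplus m}$, so it is a sheaf.

For a flat family over a commutative base, the vanishing of the perfect module $\RHom(F,\fF)$ is an open condition. Where it holds, $\RHom(P,\fF)$ is perfect and flat, hence a vector bundle. Over the locus where it has rank $m$, its frame bundle is $\DRep_m(A)$.
\end{proof}

\subsection{Charts on projective spaces}
We use the following results.

\begin{thm}\emph{(\cite{ACK})}\label{thm:ACK}
Let $E$ be a semistable sheaf on $\bP^n$. For all large $p$, and all $q$ large relative to $p$, the following hold.

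(i) There is a map $\sigma\colon\oO(-q)^{\oplus u}\to\oO(-p)^{\oplus v}$, with $u,v>0$, such that $\Hom(\sigma,E)$ is bijective.

(ii) If $E$ is stable, so is the Kronecker module $H^0(E(p))\oplus H^0(E(q))$. That is, every non-zero proper submodule $W_p\oplus W_q$ satisfies $\alpha_E(q)\dim W_p<\alpha_E(p)\dim W_q$.
\end{thm}

\begin{prop}\label{prop:exist}
Let $E$ be a polystable sheaf on $\bP^n$, $n\ge1$. For every large $p$ there is a chart $(F,\oO(-p))$ centered at $E$, on which $\oO(-k)$ is projective for all $k\ge p$.
\end{prop}
\begin{proof}
Choose a general flag of linear subspaces $\bP^n=Y_0\supset\cdots\supset Y_n=\mathrm{pt}$, so that each $E\Lo\oO_{Y_j}$ is a sheaf. Take $p$ so large that these sheaves are $p$-regular. Take $q\ge p+n$ so that Theorem~\ref{thm:ACK} applies to $E$ and to its stable summands.

\emph{Step 1.} Put $T=\bigoplus_{k=p}^q\oO(-k)$ and $B=\End(T)$, and let $B_k=\Hom(T,\oO(-k))$ be the indecomposable projective $B$-modules. The functor $\Gamma=\RHom(T,-)\colon D(\bP^n)\to D(B)$ has the left adjoint $-\Lo_BT$. Let $K$ be the direct sum of the Koszul complexes
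\begin{align*}
B_{k+n+1}\to\cdots\to B_{k+1}^{\oplus n+1}\to B_k,\qquad p\le k<q-n.
\end{align*}
Then $K\Lo_BT=0$, and the quotient of $D(B)$ by $K$ is generated by $B_{q-n},\ldots,B_q$. These modules satisfy $\RHom(B_l,K)=0$, since the Koszul complex of a polynomial ring is exact in positive internal degrees. So the morphisms among them are unchanged in the quotient, and they agree with those among $\oO(n-q),\ldots,\oO(-q)$. By Beilinson's theorem the quotient is $D(\bP^n)$. Hence $\Gamma$ is an equivalence onto $K^\perp$.

\emph{Step 2.} Regard $\sigma$ as a map $B_q^{\oplus u}\to B_p^{\oplus v}$. Then $V=\Gamma(E)$ is a $B[\sigma^{-1}]$-module. Let $E'$ be a stable summand of $E$, and $W=\bigoplus W_k$ a $B[\sigma^{-1}]$-submodule of $\Gamma(E')$. We have $v\dim W_p=u\dim W_q$. By Theorem~\ref{thm:ACK}~(ii), either $W_q=0$ or $W_p=H^0(E'(p))$. In the first case $W=0$, because a section killed by all forms of a given degree is zero. In the second case $W=\Gamma(E')$ by regularity. So $\Gamma(E')$ is simple and $V$ is semisimple.

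By Lemma~\ref{lem:shrink}, some shrinking $B'$ of $B[\sigma^{-1}]$ at $V$ kills $K$. By Step~1, $\Gamma$ then gives an equivalence $F^\perp\simeq D(B')$ for a perfect complex $F$ on $\bP^n$. The algebra $H^0B'$ is finitely presented by Lemma~\ref{lem:loc}.

\emph{Step 3.} Let $G_{j,k}$ be the derived dual of $\oO_{Y_j}(k)$. By the choice of $p$, the complex $\RHom(G_{j,p},E)$ is concentrated in degree zero. After shrinking $B'$, all the modules $\ell G_{j,p}$ are therefore projective, and $\ell\oO(-p)$ is a generator. There are triangles
\begin{align*}
G_{j+1,k+1}\to G_{j,k+1}\to G_{j,k},
\end{align*}
where $G_{n+1,k}=0$. Extensions of projective modules split. So by descending induction on $j$ and ascending induction on $k$, each $\ell G_{j,k}$ with $k\ge p$ is projective. In particular so is $\ell\oO(-k)$.

Let $\fF\in F^\perp$ satisfy $H^i\Gamma(\fF)=0$. Then $H^i(\bP^n,\fF(k))=0$ for all $k\ge p$. The sheaf associated with the graded module $\bigoplus_kH^i(\bP^n,\fF(k))$ is $\mathcal H^i(\fF)$, so $\mathcal H^i(\fF)=0$. Hence the embedding $D(B')\to D(\bP^n)$ is t-exact, which proves (a). Conditions (b) and (c) hold because $\ell\oO(-p)$ is a projective generator.
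\end{proof}

Every quasi-coherent sheaf $\fF$ in this chart has $H^{>0}(\fF(k))=0$ for $k\ge p$. By the Koszul complex, it follows that
\begin{align}\label{eq:gg}
\fF(k)\text{ is globally generated for }k\ge p+n.
\end{align}

\section{Semistability of sheaves in charts}\label{sec:ss}
A chart contains sheaves of unbounded multiplicity, so openness of semistability does not show that they are all semistable. In this section we prove that they are, after one shrinking.

\subsection{A restriction theorem}
\begin{prop}\label{prop:restrict}
Let $E$ be a semistable sheaf of dimension $d\ge1$ on $\bP^n$. There is a hypersurface $Y$, whose equation is a non-zero divisor on $E$, such that $E|_Y$ is semistable.
\end{prop}
\begin{proof}
Zero dimensional sheaves are semistable, so assume $d\ge2$. Let $K_a$ be the function field of the space of $a$-tuples $(h_1,\ldots,h_a)$ of linear forms. Over $K_a$, put $H_i=\{h_i=0\}$ and $Y_a=H_1\cup\cdots\cup H_a$. The universal hyperplane is a vector bundle over $\bP^n$, so a pure sheaf defined over $\bC$ has pure restriction to $H_i$. Hence $E|_{Y_a}$ is pure. Since semistability is open and invariant under field extension, it suffices to show that some $E|_{Y_a}$ is semistable. Suppose that none is.

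\emph{Step 1: canonical quotients.} For a subquotient $Q$ of $E|_{Y_a}$, let $\rho$ be the ratio of the $(d-1)$-dimensional multiplicities of $Q$ and $E|_{Y_a}$, and set
\begin{align*}
\epsilon(Q)=\alpha_Q-\rho\,\alpha_{E|_{Y_a}}.
\end{align*}
This is additive and has degree at most $d-2$. If $Q$ is a pure $(d-1)$-dimensional quotient with $\epsilon(Q)<0$, write the leading term of $\epsilon(Q)$ as $-ac\,t^e$ and put $\nu(Q)=(e,c,-\rho)$. Such quotients have finitely many Hilbert polynomials, by Grothendieck's lemma~\cite[Lemma~1.7.9]{HL}.

There is a unique such quotient $Q^{(a)}$ for which $\nu$ is lexicographically maximal. Indeed, fix the maximal $e$. By additivity, the subsheaves maximizing $\epsilon$ modulo terms of degree $<e$ are closed under sums. The largest one is saturated, and it is the kernel of $Q^{(a)}$. By uniqueness, $Q^{(a)}$ is invariant under permutations of the $h_i$. Likewise, the maximal quotient of $E|_{Y_a}$ over $K_{a+1}$ is invariant under translations of $h_{a+1}$, so it is the base change of $Q^{(a)}$.

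\emph{Step 2: comparison with one hyperplane.} At the generic points of $H_i\cap\Supp E$, the sheaf $Q^{(a)}$ determines a pure quotient $Q_i=E/\gG_i$ of $E|_{H_i}$. Then $Q^{(a)}$ is the image of $E\to\bigoplus Q_i$. It has a filtration whose $j$-th piece is the image $N_j$ of $\gG_1\cap\cdots\cap\gG_{j-1}$ in $Q_j$. This image contains $h_1\cdots h_{j-1}Q_j\cong Q_j(1-j)$; let $T_j$ be the quotient of $N_j$ by it. By symmetry all the $Q_j$ have the same Hilbert polynomial. So, computing $\epsilon(Q_1)$ relative to $E|_{H_1}$, we have
\begin{align}\label{eq:eps}
\epsilon(Q^{(a)})(t)=\sum_{j=1}^a\epsilon(Q_1)(t+1-j)+\sum_{j=1}^a\alpha_{T_j}(t).
\end{align}
Hence $\epsilon(Q_1)<0$. By Grothendieck's lemma for $E|_{H_1}$, the polynomial $\alpha_{Q_1}$ lies in a finite set independent of $a$.

We claim that for large $a$,
\begin{align}\label{eq:T}
\dim T_j<\deg\epsilon(Q_1)\quad\text{for all }j,
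\end{align}
where the zero sheaf has dimension $-1$. Otherwise let $\xi$ be a point of $\Supp\bigoplus T_j$ whose closure has maximal dimension $s\ge\deg\epsilon(Q_1)$. The set $I=\{i:\xi\in H_i\}$ has $|I|\ge2$ by the definition of $T_j$, and $|I|\le d$ by genericity. The stalk of $\bigoplus T_j$ at $\xi$ involves only the $Q_i$ with $i\in I$, and the order of $I$. So every permutation which is increasing on $I$ takes $\xi$ to a point of the same support. For large $a$ this gives at least $\binom a{|I|}\ge\binom a2$ distinct points. The second sum in (\ref{eq:eps}) then has degree $s$ and leading coefficient at least $\binom a2/s!$. The first sum has degree at most $s$ and leading coefficient $O(a)$. This contradicts $\epsilon(Q^{(a)})<0$, and proves (\ref{eq:T}).

\emph{Step 3: stabilization.} By (\ref{eq:eps}) and (\ref{eq:T}) we have $\nu(Q^{(a)})=\nu(Q_1)$ for large $a$, so $\nu(Q^{(a)})$ takes finitely many values. Let $Q'$ be the image of $E\to\bigoplus_{i<a}Q_i$. It is a quotient of $E|_{Y_{a-1}}$ over $K_a$. Omitting the last terms of the sums in (\ref{eq:eps}) computes $\epsilon(Q')$, so
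\begin{align*}
\nu(Q^{(a)})=\nu(Q')\le\nu(Q^{(a-1)}).
\end{align*}
Equality must hold for large $a$, and then $Q'$ is the base change of $Q^{(a-1)}$. Thus $Q_1$ does not depend on $h_a$. By symmetry it depends on no $h_j$ with $j\ge2$. So $Q_1$ is defined over $K_1$, and $Q_2$ is obtained from it by substituting $h_2$ for $h_1$.

\emph{Step 4: descent.} By (\ref{eq:T}), $T_2$ vanishes at the generic points of $H_1\cap H_2\cap\Supp E$. There we have $\gG_1\subset\gG_2+h_1E$, and by symmetry $\gG_2\subset\gG_1+h_2E$. Hence $Q_1|_{H_2}=Q_2|_{H_1}$ at these points.

Let $\eta$ be a generic point of the scheme $\Supp E$, and choose a coefficient field $\kappa$ of its Artinian local ring. Trivialize the universal hyperplane near $\eta$, with fiber coordinates $y$ for $H_1$ and $z$ for $H_2$. The generic stalks of $E|_{H_1}$ and $E|_{H_1\cap H_2}$ over $\eta$ are $E_\eta\otimes_\kappa\kappa(y)$ and $E_\eta\otimes_\kappa\kappa(y,z)$. We have shown that the quotient of the latter given by $Q_1$ is defined over both $\kappa(y)$ and $\kappa(z)$. So it is defined over $\kappa$, and comes from a quotient module of $E_\eta$.

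These quotient modules determine a pure quotient $\overline Q$ of $E$ over $\bC$. We have $\overline Q|_{H_1}=Q_1$, since both are pure and they agree generically. Put $\delta=\alpha_{\overline Q}-\rho\,\alpha_E$. Then $\delta(t)-\delta(t-1)=\epsilon(Q_1)<0$, so $\delta<0$. This contradicts the semistability of $E$.
\end{proof}

\subsection{A uniform bound on sections}
For a coherent sheaf $\gG$ of dimension at most $d=\deg\alpha$, put $\rho(\gG)=\lim_{t\to\infty}\alpha_\gG(t)/\alpha(t)$.

\begin{prop}\label{prop:uniform}
Let $E$ be a polystable sheaf on $\bP^n$ with Hilbert polynomial $\alpha$. There are a chart $(F,P)$ centered at $E$ and an integer $k_0$ with the following properties. Every coherent sheaf $\fF\in F^\perp$ has Hilbert polynomial proportional to $\alpha$. Every subsheaf $\gG\subset\fF$ satisfies
\begin{align}\label{eq:bound}
h^0(\gG(k))\le\rho(\gG)\alpha(k),\qquad k\ge k_0,
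\end{align}
with equality if $\alpha_\gG=\rho(\gG)\alpha$. In particular $\fF$ is semistable or zero.
\end{prop}
\begin{proof}
Start with a chart $(F,\oO(-p))$ from Proposition~\ref{prop:exist}. By Lemma~\ref{lem:shrink}~(ii), we can arrange that $\oO(-k)^{\oplus\alpha(p)}\cong\oO(-p)^{\oplus\alpha(k)}$ on the chart for $p\le k\le p+n$. Then $\alpha(p)\alpha_\fF$ and $\alpha_\fF(p)\alpha$ agree at $n+1$ points, so they are equal.

We prove the rest by induction on $d$. For $d=0$, equality always holds in (\ref{eq:bound}). Let $d\ge1$, and take $Y=\{f=0\}$, of degree $a$, as in Proposition~\ref{prop:restrict}. Apply the induction hypothesis to the polystable sheaf associated with $E|_Y$, whose Hilbert polynomial is $\alpha(t)-\alpha(t-a)$. We obtain a chart $(F_Y,P_Y)$ containing $E|_Y$, and an integer $k_Y$.

By Lemma~\ref{lem:shrink}~(i), we can shrink our chart so that $F_Y\otimes\oO_Y^\vee$ is zero and $P_Y\otimes\oO_Y^\vee$ is projective on it; here duals and tensor products are derived. Then for a sheaf $\fF\in F^\perp$, the complex $\fF\Lo\oO_Y$ lies in $F_Y^\perp$ and corresponds to a module in degree zero. So it is a sheaf, i.e.\ $f$ is a non-zero divisor on $\fF$.

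Next fix a large $k_0\ge k_Y$. For each $k$ with $k_0\le k<k_0+a$, choose $l\gg k$ with $l\equiv k$ modulo $a$ and $\alpha(l)>\alpha(k)>0$. Choose a map $\sigma$ for the pair $(k,l)$ as in Theorem~\ref{thm:ACK}~(i). Shrink the chart so that the cones of these $a$ maps are zero on it.

Let $\fF\in F^\perp$ be coherent and $\gG\subset\fF$. To prove (\ref{eq:bound}), we may enlarge $\gG$ without changing $\rho(\gG)$, so that $\fF/\gG$ is pure of dimension $d$ or zero. Then $f$ is a non-zero divisor on $\fF/\gG$, so $\gG|_Y\subset\fF|_Y$. Put $\delta(k)=h^0(\gG(k))-\rho(\gG)\alpha(k)$. The sequence $0\to\gG(-a)\to\gG\to\gG|_Y\to0$ and the induction hypothesis give
\begin{align}\label{eq:mono}
\delta(k+a)\le\delta(k),\qquad k\ge k_0.
\end{align}
For each chosen pair $(k,l)$, the map $\Hom(\sigma,\fF)$ is bijective, so $\Hom(\sigma,\gG)$ is injective. Together with (\ref{eq:mono}) this gives
\begin{align*}
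\frac{\delta(k)}{\alpha(k)}\le\frac{\delta(l)}{\alpha(l)}\le\frac{\delta(k)}{\alpha(l)}.
\end{align*}
Hence $\delta(k)\le0$ for $k_0\le k<k_0+a$, and then for all $k\ge k_0$ by (\ref{eq:mono}).

Finally suppose that $\alpha_\gG=\rho(\gG)\alpha$. By (\ref{eq:bound}), $\gG$ equals its enlargement. As $\delta(k)=0$ for $k\gg0$, (\ref{eq:mono}) gives $\delta(k)\ge0$ for $k\ge k_0$.
\end{proof}

\subsection{Semistable charts}
We return to a general $X$. Let $\sS_\alpha$ be the abelian category of semistable sheaves with Hilbert polynomial proportional to $\alpha$, including zero. Let $r\ge1$. We say that $P\in\Perf(X)$ has \emph{rank $r$ at} a polystable sheaf $E\in M_\alpha$ if, for each stable summand $E'$ of $E$, the complex $\RHom(P,E')$ is concentrated in degree zero and has dimension $r\rho(E')$.

\begin{defi}
A chart $(F,P)$ is semistable of degree $r$ if the coherent sheaves $\fF\in F^\perp$ form a Serre subcategory of $\sS_\alpha$ and satisfy $\dim\Hom(P,\fF)=r\rho(\fF)$.
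\end{defi}

In such a chart, the finite dimensional simple modules are exactly the stable sheaves in $F^\perp$. Its shrinkings are semistable by $(*)$.

\begin{thm}\label{thm:sschart}
If $P$ has rank $r$ at $E\in M_\alpha$, there is a semistable chart $(F,P)$ of degree $r$ containing $E$.
\end{thm}
\begin{proof}
Replacing $\oO_X(1)$ by a power changes neither $\sS_\alpha$ nor $\rho$. So we may assume that it defines an embedding $i\colon X\to\bP^n$.

We first find a semistable chart for $i_*E$. Let $F_0$ and $k_0$ be given by Proposition~\ref{prop:uniform}. Construct $(F,\oO(-p))$ as in Proposition~\ref{prop:exist} with $p\ge k_0$, and shrink it so that $F^\perp\subset F_0^\perp$. Its coherent sheaves lie in $\sS_\alpha$. Since $F^\perp$ is triangulated, it remains to show that they are closed under subobjects in $\sS_\alpha$.

Let $\gG\subset\fF$ be such a subobject. In the notation of Proposition~\ref{prop:exist}, consider the $B$-submodule $W=\bigoplus_{k=p}^qH^0(\gG(k))$ of $\Gamma(\fF)$. By the equality in (\ref{eq:bound}), the injective map $\Hom(\sigma,W)$ is bijective. So $W$ is a $B[\sigma^{-1}]$-module, and by $(*)$ it is a $B'$-module. Thus $W=\Gamma(\gG')$ for a subsheaf $\gG'\subset\fF$ lying in $F^\perp$. By (\ref{eq:gg}) for $k=q$, we have $\gG'\subset\gG$. The Hilbert polynomials of these two sheaves are proportional to $\alpha$ and agree at $q$. Hence $\gG=\gG'\in F^\perp$.

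Now pass to $X$. An object $\fF\in D(X)$ is orthogonal to $\mathbf Li^*F$ if and only if $i_*\fF\in F^\perp$. As $i_*$ is t-exact and conservative, the pair $(\mathbf Li^*F,\oO_X(-p))$ inherits all the conditions of a semistable chart, except possibly (c). Its sheaves are the sheaves $\fF\in F^\perp$ killed by a finite set of equations $f_j$ of $X$. By (\ref{eq:gg}), this means that the maps
\begin{align*}
f_j\colon H^0(\fF(p+n))\to H^0(\fF(p+n+\deg f_j))
\end{align*}
vanish. These maps are induced by maps of projective modules over the algebra $A$ of the chart on $\bP^n$. So they vanish if and only if the module of $\fF$ is killed by the entries of finitely many fixed matrices. Therefore the new $H^0$ is the quotient of $H^0A$ by a finitely generated ideal, and (c) holds.

Finally, by Lemma~\ref{lem:shrink}, after shrinking at $E$ we have $P^{\oplus\alpha(p)}\cong\oO_X(-p)^{\oplus r}$ on the chart. So we can replace $\oO_X(-p)$ by $P$, and the degree becomes $r$.
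\end{proof}

\section{Algebraic NCDG structures on the moduli spaces of semistable sheaves}\label{sec:moduli}
In this section we assemble the charts, and then complete them along commutators.

\subsection{Existence of an algebraic NCDG structure}
For $P\in\Perf(X)$, let $\aA^P$ be the sheaf on $M_\alpha$ defined as in (\ref{intro:A}), with $P$ in place of $\oO_X(-p)$. By boundedness, for $p\gg0$ the sheaf $\oO_X(-p)$ has rank $\alpha(p)$ at every point of $M_\alpha$. So the following result contains Theorem~\ref{intro:main}.

\begin{thm}\label{thm:main}
The points of $M_\alpha$ at which $P$ has rank $r$ form an open subset, on which $\aA^P$ is an algebraic NCDG structure of degree $r$. This subset is covered by affine open subsets $U_F$, attached to semistable charts $(F,P)$, whose algebras $A$ satisfy (i)--(iv) of Theorem~\ref{intro:main} with $\aA^P$ in place of $\aA_\alpha$.
\end{thm}
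\begin{proof}
Take a chart as in Theorem~\ref{thm:sschart}. Property (i) is Proposition~\ref{prop:finite}. Property (ii) follows from the definition of a semistable chart and Proposition~\ref{prop:moduli}.

By the same proposition, $[\DRep_m(A)/\GL_m]$ is the open substack of $\fM_{m\alpha/r}$ consisting of the sheaves in $F^\perp$. By the Serre property it is a union of S-equivalence classes. The moduli scheme is a good quotient, so this substack is the preimage of an open subscheme of $M_{m\alpha/r}$, and that subscheme is its categorical quotient $\Rep_m(H^0A)/\!/\GL_m$. This proves (iii), and defines $U_F$ for $m=r$. The complex $P$ has rank $r$ at each point of $U_F$, which gives the openness.

For an open subset $U\subset U_F$ we have $F\in{}^\perp U$. By Theorem~\ref{thm:neeman}, the functor $\Perf(X)/F\to\Perf(A)$ is an equivalence up to direct summands. It sends $P$ to $A$, and it matches the two subcategories denoted ${}^\perp U$, again up to summands. So it induces quasi-isomorphisms on the endomorphism algebras in the quotients, compatibly with restriction of $U$. This proves (iv).
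\end{proof}

\begin{rmk}
Let $E_1,\ldots,E_s$ be the distinct stable summands of $E\in M_\alpha$. By Lemma~\ref{lem:stalk}, $H^0$ of the stalk of $\aA_\alpha$ at $E$ is a semilocal ring whose simple modules are the spaces $H^0(E_i(p))$.

If $X$ is smooth, then $A_F$ is homologically smooth. If moreover $X$ is connected with trivial canonical bundle, then $A_F$ is Calabi-Yau of dimension $\dim X$ as a bimodule. Indeed both properties pass to localizations by~\cite[Proposition~3.10]{Ke2}.
\end{rmk}

\subsection{Fine moduli spaces}
From now until Subsection~\ref{subsec:exam}, let $\alpha$ be primitive. Then there are finite sums $P_1,P_2$ of sheaves $\oO_X(-k)$, $k\gg0$, such that the rank of $P_1$ on $M_\alpha$ exceeds that of $P_2$ by one. If $\eE$ is the universal family, the line bundle
\begin{align*}
\lambda=\det\RHom(P_1,\eE)\otimes\det\RHom(P_2,\eE)^{-1}
\end{align*}
on $\fM_\alpha$ has weight one. We realize $\bM_\alpha$ as its frame bundle. This also normalizes the universal sheaf on $X\times M_\alpha$.

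We recall how the NC structures of~\cite{To1} are characterized. An algebra is \emph{NC nilpotent} if Kapranov's commutator filtration on it is finite. For such an algebra $R$, let $h_\alpha(R)$ be the set of isomorphism classes of triples $(g,\fF,\psi)$. Here $g\colon\Spec R^{ab}\to M_\alpha$ is a morphism, $\fF$ is an $R$-flat finitely presented $\oO_X\otimes R$-module, and $\psi\colon\fF^{ab}\cong g^*\eE$.

An \emph{NC hull} of $h_\alpha$ over an affine open subset $U$ is an affine NC scheme with a map to $h_\alpha|_U$ which is bijective on commutative algebras and formally smooth. Formal smoothness is tested on central extensions, i.e.\ surjections with central square zero kernel. An NC hull is unique up to isomorphism~\cite[Lemma~2.11]{To1}, and the quasi NC structure of $M_\alpha$ consists of these hulls.

\begin{thm}\label{thm:fine}
Every point of $M_\alpha$ lies in a semistable chart $(F,L)$ of degree one, with algebra $\Lambda=\bC\langle Z\rangle$, such that
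\begin{align*}
A_F\simeq\Mat_r(\Lambda),\qquad\aA_\alpha|_{U_F}\simeq\Mat_r(\widetilde\Lambda),\qquad\bM_\alpha|_{U_F}\simeq\Spec\Lambda^{ab}.
\end{align*}
The NC completion of $H^0\Lambda$ is an NC hull of $h_\alpha$ over $U_F$.
\end{thm}
\begin{proof}
Take a semistable chart containing the stable sheaf $E$. By Lemma~\ref{lem:shrink}, after shrinking, $P_1$ and $P_2$ are projective and there is a split injection $P_2\to P_1$ in $\Perf(X)/F$. Its cone is represented by some $L\in\Perf(X)$, which has rank one at $E$. Shrinking again, we obtain $\oO_X(-p)\cong L^{\oplus r}$ on the chart. This gives the first two equivalences. On the chart we have $\lambda\cong\RHom(L,\eE)$, so Proposition~\ref{prop:moduli} gives the third.

By the same proposition, a homomorphism $H^0\Lambda\to R$ is a flat family $\fF$ in $F^\perp$ together with a basis of $\RHom(L,\fF)$. For NC nilpotent $R$, the reduction of the basis to $R^{ab}$ determines $g$ and $\psi$. This defines a map $\Hom(H^0\Lambda,-)\to h_\alpha|_{U_F}$, which is bijective on commutative algebras.

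Conversely, let $(g,\fF,\psi)\in h_\alpha|_{U_F}(R)$. The $R$-modules $\RHom(F,\fF)$ and $\RHom(L,\fF)$ have derived reductions $0$ and $R^{ab}$. Using the finite commutator filtration of $R$, we see that the first is zero, and that the second is free on any lift of the basis given by $\psi$. In particular bases lift along central extensions. This is the required formal smoothness.
\end{proof}

\subsection{Quasi NCDG structures by completion}
Let $\overline B=\overline R\otimes S(W)$ be a commutative dg-algebra, with $\overline R$ smooth and $W$ in negative degrees. Let $R$ be an NC smooth thickening of $\overline R$~\cite[Theorem~1.6.1]{Kap}. Let $B^{\le k}$ be the quotient of the free product $R*T(W)$ by the $(k+1)$-st step of the commutator filtration, and put $B=\varprojlim B^{\le k}$. Then $B^{\le0}=\overline B$, and each $B^{\le k}\to B^{\le k-1}$ is a central extension.

A smooth affine NCDG structure on $\overline B$ is a lift of its differential to $B$. (In~\cite{To2} the differential is given before taking the limit; only the tower is used to define the sheaf, and we allow any differential on the tower.) A smooth quasi NCDG structure on a separated dg-scheme consists of such structures on an affine cover, together with isomorphisms on the overlaps whose abelianizations are the identity~\cite[Definition~2.11]{To2}. Maps from $B$ are understood to be continuous.

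\begin{lem}\label{lem:lift}
Let $\Lambda=\bC\langle Z\rangle$ be of finite type, and let $\overline f\colon\Lambda\to\overline B$ induce an open immersion of derived schemes $\Spec\overline B\to\Spec\Lambda^{ab}$.

(i) The differential of $\overline B$ lifts to $B$ in such a way that $\overline f$ lifts to a dg-map $f\colon\Lambda\to B$.

(ii) Let $C'\to C$ be a central extension of NC nilpotent dg-algebras. Suppose given dg-maps $\phi\colon B\to C$ and $g\colon\Lambda\to C'$, and a homotopy $H\colon\Lambda\to C[t,dt]$ from the reduction of $g$ to $\phi f$. Then $\phi$ lifts to $\phi'\colon B\to C'$, and $H$ lifts to a homotopy from $g$ to $\phi'f$.
\end{lem}
\begin{proof}
The K\"ahler differentials of $\overline B$ and $\Lambda^{ab}$ compute their cotangent complexes. So for every dg $\overline B$-module $J$ we have a quasi-isomorphism
\begin{align}\label{eq:der}
\Der(\overline B,J)\to\Der(\Lambda^{ab},J).
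\end{align}
Note also that derivations into central bimodules factor through abelianizations.

(i) Suppose that the differential $\partial$ and the map $f$ are defined for $B^{\le k-1}$. Let $J$ be the kernel of $B^{\le k}\to B^{\le k-1}$. Lift $\partial$ to a derivation of $B^{\le k}$, and $f$ to a map of graded algebras, by choosing their values on $W$ and $Z$. Then $\partial^2$ and $\partial f-f\partial$ are derivations with values in $J$. In particular $\partial^2$ kills $J$, so $J$ is a dg $\overline B$-module. The two derivations form a cocycle in the cone of (\ref{eq:der}). Hence there are $u\in\Der^1(\overline B,J)$ and $v\in\Der^0(\Lambda^{ab},J)$ with
\begin{align*}
\partial^2=\partial u+u\partial,\qquad\partial f-f\partial=uf+\partial v-v\partial.
\end{align*}
The pair $(\partial-u,f-v)$ is the required lift to $B^{\le k}$.

(ii) Let $J$ be the kernel of $C'\to C$. Since $R$ is NC smooth, $\phi$ lifts to a map $\phi'$ of graded algebras. Since $\Lambda$ is free, $H$ lifts to a map $H'$ of graded algebras with end points $g$ and $\phi'f$. Their failures to commute with the differentials form a $1$-cocycle in
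\begin{align*}
\Der(\overline B,J)\times_{\Der(\Lambda^{ab},J)}\Der(\Lambda^{ab},J_0).
\end{align*}
Here $J_0\subset J[t,dt]$ is the kernel of evaluation at $0$, and it maps onto $J$ by evaluation at $1$. As $J_0$ is acyclic and (\ref{eq:der}) is a quasi-isomorphism, this complex is acyclic. Subtracting a primitive of the cocycle from $(\phi',H')$ gives the required lifts.
\end{proof}

\begin{thm}\label{thm:quasi}
Let $(N,\oO_{N,\bullet})$ be a separated smooth commutative dg-scheme presenting $\bM_\alpha$, or an open part of it. The charts of Theorem~\ref{thm:fine} induce a smooth quasi NCDG structure on it, whose zero-th truncation consists of NC hulls of $h_\alpha$.
\end{thm}
\begin{proof}
Cover $N$ by small affine open subsets $U_i$, with coordinate dg-algebras $\overline B_i$, such that $U_i\cap M_\alpha$ lies in a chart $(F_i,L_i)$ with algebra $\Lambda_i$. The open immersions are represented by maps $\overline f_i\colon\Lambda_i\to\overline B_i$. Lemma~\ref{lem:lift}~(i) gives NCDG structures $B_i$ and maps $f_i\colon\Lambda_i\to B_i$.

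Homotopies into ordinary algebras are constant. So Lemma~\ref{lem:lift}~(ii) shows that $\Hom(B_i,-)\to\Hom(H^0\Lambda_i,-)$ is formally smooth on NC nilpotent algebras. By Theorem~\ref{thm:fine}, the truncation of $B_i$ is therefore an NC hull.

Now restrict $B_i$ and $B_j$ to $U_i\cap U_j$. They remain of the above form by~\cite[Lemma~2.8]{To2}, and they have the same abelianization $\overline B$. The map $f_i$ classifies a flat family $\fF$ over $B_i$ which lifts the universal family over $\overline B$. The perfect $B_i$-modules $\RHom(F_j,\fF)$ and $\RHom(L_j,\fF)$ reduce to $0$ and $\overline B$.

A perfect $B_i$-module is the homotopy limit of its reductions to the $B_i^{\le k}$, and the kernels in this tower of algebras are connective $\overline B$-modules. So the first module is zero, and the basis of the second lifts from $\overline B$ to a basis over $B_i$. By Proposition~\ref{prop:moduli} we obtain a map $g\colon\Lambda_j\to B_i$ whose reduction is homotopic to $\overline f_j$.

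Applying Lemma~\ref{lem:lift}~(ii) along the tower $B_i^{\le k}$ gives a dg-map $\phi_{ij}\colon B_j\to B_i$ with $\phi_{ij}^{ab}=\mathrm{id}$. The compositions of $\phi_{ij}$ and $\phi_{ji}$ induce the identity on the graded pieces of the commutator filtration. Hence $\phi_{ij}$ is an isomorphism.
\end{proof}

\begin{rmk}\label{rmk:model}
The model $N_\alpha$ in Theorem~\ref{intro:toda} is built from graded modules in a finite range of degrees $[p,q]$. It need not present $\bM_\alpha$; for Quot schemes this phenomenon is pointed out in~\cite{BKS}.

For example, let $X$ be a smooth conic and $\alpha=1$. The coordinate ring has Hilbert series $\eta(t)=(1+t)/(1-t)^2$. In the notation of~\cite[Section~4]{To2}, the complex $\bigoplus_{n\ge0}\Hom_{\rm gr}(\mathfrak m^{\otimes n},\End W_\bullet)$ has Euler characteristic equal to the coefficient of $t^{q-p}$ in $1/((1-t)^2\eta(t))$, which is $(-1)^{q-p}$. So the tangent complex of $N_\alpha$ has rank $0$ or $2$, while $\bM_\alpha=X$ is a smooth curve. The algebras $A_F$ give the correct derived structure in all degrees.
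\end{rmk}

\subsection{Examples}\label{subsec:exam}
\begin{exam}
Let $X$ be integral, $x\in X$ a smooth point, and $L$ the derived dual of $\oO_x$. Then $L$ has rank one at every line bundle. By Theorem~\ref{thm:main}, the Picard scheme of $X$ carries a global algebraic NCDG structure of degree one.
\end{exam}

\begin{exam}
Let $X=\bP^2$, and let $M_\alpha\cong\bP^2$ parametrize the ideal sheaves of points. The complex $L=\oO(1)[-1]$ has rank one everywhere, so $\aA^L$ is a global structure of degree one.

Take the line $l=\{x_0=0\}$ and $F=\oO\oplus\oO_l(2)$. The objects of $\oO^\perp$ are the cones of maps $W\otimes\oO(-2)\to W'\otimes\oO(-1)$. Orthogonality to $\oO_l(2)$ says that the coefficients of $x_1,x_2$ give an isomorphism $W^{\oplus2}\cong W'$. So $(F,L)$ is a chart whose algebra is the free algebra $\bC\langle u,v\rangle$. A module $W$ corresponds to the cokernel of
\begin{align*}
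(x_1-ux_0,\ x_2-vx_0)\colon W\otimes\oO(-2)\to W^{\oplus2}\otimes\oO(-1).
\end{align*}
If $\dim W=m$, this sheaf has rank $m$, $c_1=0$ and $c_2=m$. The simple modules with $m\ge2$ are lost under NC completion.
\end{exam}

\begin{exam}
Semistability cannot be weakened to simplicity. Let $X$ be a smooth connected curve and $(F,P)$ any chart. Then $F\ne0$, since otherwise $\oO_X$ would have finite length. A non-zero coherent sheaf orthogonal to a non-zero perfect complex on $X$ is semistable, by the elementary half of Faltings' criterion~\cite{Fal}. Together with Theorem~\ref{thm:sschart}, this shows that a non-zero coherent sheaf on $X$ lies in a chart if and only if it is semistable.
\end{exam}

\end{document}
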